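\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\zo}{\{0,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\RCC}{\mathsf{R}}
\newcommand{\Ps}{\mathsf{Ps}}
\newcommand{\GapHD}{\textup{\textsc{GapHD}}}
\newcommand{\GapMaj}{\textup{\textsc{GapMaj}}}
\newcommand{\IP}{\mathrm{IP}}

\title{The Pseudodeterministic Complexity of Gap Hamming Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
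\maketitle

\begin{abstract}
\noindent
The $n$-bit Gap Hamming Distance problem has randomized communication complexity $O(1)$. We prove that its pseudodeterministic complexity is $\Omega(n^{2/3})$. This strengthens both sides of the $O(\log n)$-vs-$\Omega(\sqrt n)$ separation of G\"o\"os, Harms, Riazanov, Sofronova, Sokolov, and Yuan (STOC 2026). Those authors conjectured that the right bound for Gap Hamming Distance is $\Omega(n)$. We disprove the conjecture: every partial function of constant randomized cost has a pseudodeterministic protocol of cost $n^{3/4+o(1)}$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Alice and Bob hold strings $x,y\in\zo^n$ and want to know whether they are close or far apart. For a constant $\alpha\in(0,1/2)$, this is the \textsc{Gap Hamming Distance} problem
\[
\GapHD_\alpha(x,y):=
\begin{cases}
1&\text{if } |x\oplus y|\ge(1-\alpha)n,\\
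0&\text{if } |x\oplus y|\le\alpha n,\\
*&\text{otherwise.}
\end{cases}
\]
With shared randomness it costs $O(1)$ bits, since the players can compare a few random coordinates. At intermediate distances, however, two runs of this protocol will often disagree.
\begin{center}
\emph{How much more does it cost to commit to one answer on every input?}
\end{center}
Write $\RCC(F)$ for the public-coin randomized communication complexity of a partial function $F$, with error $1/3$. A \emph{completion} of $F$ is a total boolean function that agrees with $F$ outside $F^{-1}(*)$. The \emph{pseudodeterministic} complexity $\Ps(F)$ is the minimum of $\RCC(f)$ over all completions $f$.

G\"o\"os, Harms, Riazanov, Sofronova, Sokolov, and Yuan \cite{GHRSSY26} constructed a partial function with $\RCC(F)=O(\log n)$ and $\Ps(F)=\Omega(\sqrt n)$. Our main theorem lowers the first quantity to a constant and raises the exponent of the second.

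\begin{theorem}\label{thm:main}
For every constant $\alpha\in(0,1/2)$, the problem $\GapHD_\alpha$ has randomized communication complexity $O(1)$ and pseudodeterministic communication complexity $\Omega(n^{2/3})$.
\end{theorem}

The same authors conjectured that $\Ps(\GapHD_{1/3})=\Omega(n)$ \cite[Conjecture~2]{GHRSSY26}. This turns out to be false, and no other constant-cost problem can achieve a linear separation either.

\begin{theorem}\label{thm:upper}
Every $F\colon\zo^n\times\zo^n\to\{0,1,*\}$ satisfies
\[
\Ps(F)\le 2^{\RCC(F)}\cdot n^{3/4}\cdot 2^{O(\sqrt{\log n})}.
\]
In particular, $\Ps(\GapHD_\alpha)\le n^{3/4+o(1)}$.
\end{theorem}

The best previous lower bound for $\GapHD$, or for any problem of constant randomized cost, was $\Omega(\log\log n)$, due to Blondal, Hatami, Hatami, Lalov, and Tretiak \cite{BHHLT25}. After \cite{GHRSSY26}, Watson \cite{Wat26} obtained a $\widetilde\Omega(\sqrt n)$ lower bound for a problem whose randomized protocol has zero-sided error. We do not recover that feature. As far as we know, no exponent above $1/2$ was known for any partial boolean function of polylogarithmic randomized cost.

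\begin{center}
\begin{tabular}{llll}
\toprule
& Problem & Randomized & Pseudodeterministic\\
\midrule
\cite{BHHLT25} & $\GapHD$ & $O(1)$ & $\Omega(\log\log n)$\\
\cite{GHRSSY26} & $\GapMaj\circ\IP$ & $O(\log n)$ & $\widetilde\Omega(\sqrt n)$\\
\cite{Wat26} & another lift by $\IP$ & $O(\log n)$, zero-sided & $\widetilde\Omega(\sqrt n)$\\
This paper & $\GapHD$ & $O(1)$ & $\Omega(n^{2/3})$ and $\le n^{3/4+o(1)}$\\
\bottomrule
\end{tabular}
\end{center}

Here $\GapMaj$ is the partial function with $\GapHD_{1/3}(x,y)=\GapMaj(x\oplus y)$, and $\IP$ is inner product modulo $2$. Theorem~\ref{thm:main} also improves the $\Omega(\sqrt n)$ bound of Gavinsky \cite{Gav25} for parity decision trees, as well as the bound of \cite{GHRSSY26} for their own function.

\begin{corollary}
Every completion of $\GapMaj$ needs $\Omega(n^{2/3})$ randomized parity queries. Also, $\Ps(\GapMaj\circ\IP_m^n)=\Omega(n^{2/3})$ for every gadget size $m\ge2$.
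\end{corollary}
\begin{proof}
A parity query to $x\oplus y$ costs two bits of communication. For the second statement, $\IP_2((a,1),(1,b))=a\oplus b$, so $\GapHD_{1/3}$ is a submatrix of $\GapMaj\circ\IP_m^n$.
\end{proof}

\subsection{Our techniques}

The lower bound keeps the outer structure introduced by Gavinsky \cite{Gav25} and used in \cite{GHRSSY26,Wat26}. One alternates between perturbing the input distribution so slightly that the protocol does not notice, and restricting to a leaf to repair the error. We replace the lifting machinery by optimal transport in Gaussian space. A transport map lets the players simulate any product distribution from Gaussian noise, and the perturbation consists of correlating that noise. The analysis uses Talagrand's transportation inequality \cite{Tal96} and a theorem of Hadar, Liu, Polyanskiy, and Shayevitz \cite{HLPS19} on detecting correlation, which sharpens the Gap Hamming lower bound of Chakrabarti and Regev \cite{CR12}. The way we shrink a Gaussian around a moving center is a discrete form of Eldan's stochastic localization \cite{Eld13}.

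The upper bound defines a completion by a long deterministic computation. Part of the computation's own history serves as the seed for its samples. If the samples behave typically, the outcome is settled early. If they do not, the seed can be guessed from a small part of the input and then checked. Taking seeds from the input goes back to Goldreich and Wigderson \cite{GW02}, and a repeated win--win of this flavor appears in the pseudodeterministic construction of primes \cite{CLORS23}. Our check is an incremental version of the Merlin--Arthur protocol of Aaronson and Wigderson \cite{AW09}, in the spirit of incremental PCPs and tree PCPs \cite{NPR19,MRR25}.

\subsection{History and Motivations}

The notion of pseudodeterminism is due to Gat and Goldwasser \cite{GG11} and, independently, Huynh and Nordstr\"om \cite{HN12}. For partial boolean functions it measures how much of the power of randomness comes from having a promise. Recently, Gavinsky \cite{Gav26} and Wang and Wu \cite{WW26} turned promise problems into total functions by attaching algebraically checkable certificates to the input. A completion has no room for such extra input, so the protocol of Theorem~\ref{thm:upper} has to find its certificate unaided.

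\subsection{Open Problems}

\paragraph{The exponent.} Our bounds do not meet. We leave open where between $2/3$ and $3/4$ the exponent of $\Ps(\GapHD_\alpha)$ lies.

\paragraph{Logarithmic cost.} Theorem~\ref{thm:upper} says nothing once $\RCC(F)\ge\frac14\log n$. Is there a partial function with $\RCC(F)=O(\log n)$ and $\Ps(F)=n^{1-o(1)}$?

\section{Warm-Up and Proof Overview}

This section is informal, and the later proofs do not rely on it.

\subsection{Warm-Up: The Exponent 2/3 for Decision Trees}

Suppose a completion $f$ of $\GapMaj$ has a randomized decision tree of depth $c$ and small error. Maintain a subcube and a bias $p$ such that $f=1$ with probability at least $1/2$ when the free bits are independent with mean $p$. By symmetry, we can start from the whole cube and $p=1/2$.

With $c$ queries one cannot tell bias $p$ from bias $p-\delta$, where $\delta$ is a small multiple of $1/\sqrt c$. A deterministic tree that is accurate under both biases therefore has a $1$-leaf on which $f$ is mostly $1$ under the new bias. Restrict to this leaf and repeat. After $O(\sqrt c)$ stages the bias is $0.1$ and only $O(c^{3/2})$ bits are fixed. Unless $c^{3/2}=\Omega(n)$, almost all remaining inputs have low weight, a contradiction.

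Sensitivity gives a better bound for decision trees, so what matters here is the accounting. The earlier arguments plant about $n/c$ bits per stage so that the planted bits \emph{miss} the queried ones. We change about $n/\sqrt c$ bits per stage and let the changes hide in the sampling noise.

\subsection{Proof Overview}

\paragraph{Lower bound.} In place of a subcube we maintain a product distribution $P\times Q$ on $\R^n\times\R^n$ under which $f$ is mostly $1$. Both factors are dense in one Gaussian $\N(m,s)$. Each stage has three steps.
\begin{enumerate}
\item The players generate their inputs from Gaussian sources, and we give those sources correlation $\delta\approx1/\sqrt c$ through a shared vector $\bm w$. The \emph{Closeness Lemma} says that the protocol does not notice.
\item Given $\bm w$, the inputs are independent again. The \emph{Deficit Lemma} says that they are essentially dense in a common Gaussian of variance $(1-\delta)s$.
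\item We restrict to a leaf, which costs a factor $2^{O(c)}$ in density.
\end{enumerate}
After $O(\sqrt c)$ stages the variance is a small constant, so the two inputs should agree in sign almost everywhere. The total loss in density is only $2^{O(c^{3/2})}$.

\paragraph{Upper bound.} Let $\mu=|x\oplus y|/n$. A threshold starts at $1/2$ and takes $T$ steps of size $v=\Theta(1/T)$. Each step estimates $\mu$ on $n/T$ coordinates and moves the threshold \emph{away} from the estimate. The completion compares the true $\mu$ with the final threshold.

Typically the threshold runs away from $\mu$ from the start, and a rough estimate of $\mu$ determines the answer. The difficulty is that a misleading estimate may turn it around. To handle this, we let the history of the computation choose the coordinates used in each step. Few histories lead to a run of misleading estimates, and the \emph{List Lemma} finds all of them from about $T^3$ input bits. The \emph{Trace Lemma} checks a proposed history with about $n/T$ bits. Balancing the two costs gives $T=n^{1/4}$.

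\paragraph{Conventions.} Random variables are bold. The output of a protocol is determined by its transcript and public coins, so a deterministic protocol of cost $c$ partitions the inputs into at most $2^c$ labelled rectangles. We write $\log$ for the base-$2$ logarithm and measure $\KL$ in nats. Sets and maps on Euclidean spaces are Borel.

\section{Proof of the Main Theorem}

We prove a dimension-free statement about all total functions. Let $\mu_\eta$ be the distribution on $\zo^n\times\zo^n$ in which $\bm x$ is uniform and $\bm y$ is obtained by flipping each bit of $\bm x$ independently with probability $\eta$.

\begin{theorem}\label{thm:detailed}
For every $\eta\in(0,1/2)$ there is a constant $C_\eta$ with the following property. If $f\colon\zo^n\times\zo^n\to\zo$ equals $1$ on at least half of its inputs, then
\[
\Pr_{\mu_\eta}[f=1]\ge\exp\!\big(-C_\eta(\RCC(f)+1)^{3/2}\big).
\]
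\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Theorem~\ref{thm:detailed}]
The $O(1)$ upper bound is by sampling. Let $f$ be a completion of $\GapHD_\alpha$. The function $1-f(x,y\oplus1^n)$ is also a completion and has the same complexity, so we may assume that $f=1$ on at least half of the inputs. For $\eta=\alpha/2$, Hoeffding's inequality gives
\[
\Pr_{\mu_\eta}[f=1]\le\Pr_{\mu_\eta}\big[|\bm x\oplus\bm y|>\alpha n\big]\le e^{-\alpha^2n/2}.
\]
Hence $C_\eta(\RCC(f)+1)^{3/2}\ge\alpha^2n/2$.
\end{proof}

To prove Theorem~\ref{thm:detailed}, extend $f$ to real inputs by having each player replace each coordinate by its sign bit. After error reduction we are in the following situation, with $c=O(\RCC(f)+1)$.

\begin{assumption}\label{ass}
The total function $f\colon\R^n\times\R^n\to\zo$ has a randomized protocol of cost $c\ge1$ whose error is at most $0.01$ on every input.
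\end{assumption}

Let $\N(m,s)$ be the Gaussian on $\R^n$ with mean $m$ and covariance $sI$, and let $\gamma:=\N(0,1)$.

\begin{definition}[Deficit]
A distribution $P$ has \emph{deficit at most $D$} in $\N(m,s)$ if $P(E)\le e^D\cdot\N(m,s)(E)$ for every set $E$. A triple $(m,s,D)$ is \emph{good} if there are distributions $P,Q$, both of deficit at most $D$ in $\N(m,s)$, with $\Pr_{P\times Q}[f=1]\ge1/2$.
\end{definition}

\begin{lemma}[Stage Lemma]\label{lem:stage}
Under Assumption~\ref{ass}, let $0<\delta\le1/(10\sqrt c)$ and let $(m,s,D)$ be good. Then, for all $w$ in a set of $\gamma$-measure at least $1/4$, the triple
\[
\big(m+\sqrt{\delta s}\,w,\quad(1-\delta)s,\quad(1+200\delta)D+c+105\big)
\]
is good.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:detailed} given Lemma~\ref{lem:stage}]
Put $\sigma:=1-\cos(\pi\eta)\in(0,1)$. Two standard Gaussians of correlation $1-\sigma$ have different signs with probability exactly $\eta$. Set
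\[
L:=\ln(1/\sigma),\qquad T:=\lceil10L\sqrt c\,\rceil,\qquad\delta:=1-e^{-L/T},\qquad s_t:=(1-\delta)^t.
\]
Then $\delta\le L/T\le1/(10\sqrt c)$ and $s_T=\sigma$. For independent $\bm w,\bm z,\bm z'\sim\gamma$ and $0\le t\le T$, define
\[
\Psi_t(m):=\Pr\Big[f\big(m+\sqrt{s_t-\sigma}\,\bm w+\sqrt\sigma\,\bm z,\ \ m+\sqrt{s_t-\sigma}\,\bm w+\sqrt\sigma\,\bm z'\big)=1\Big].
\]
We have $\Psi_0(0)=\Pr_{\mu_\eta}[f=1]$. Since $s_t-\sigma=\delta s_t+(s_{t+1}-\sigma)$, we also have
\begin{equation}\label{eq:martingale}
\Psi_t(m)=\E\big[\Psi_{t+1}(m+\sqrt{\delta s_t}\,\bm w)\big].
\end{equation}

Let $m_0:=0$, $D_0:=0$, and $D_{t+1}:=(1+200\delta)D_t+c+105$. The triple $(m_0,s_0,D_0)$ is good by the hypothesis on $f$. Suppose $(m_t,s_t,D_t)$ is good. By \eqref{eq:martingale} and $\Psi_{t+1}\ge0$, the set given by the Stage Lemma contains a point $w$ for which $m_{t+1}:=m_t+\sqrt{\delta s_t}\,w$ satisfies $\Psi_{t+1}(m_{t+1})\le4\Psi_t(m_t)$. The triple $(m_{t+1},s_{t+1},D_{t+1})$ is then good.

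After $T$ stages,
\[
D_T\le T(c+105)e^{200\delta T}\le T(c+105)e^{200L}=O_\eta(c^{3/2}).
\]
Now $\Psi_T(m_T)$ is the probability of $f=1$ under $\N(m_T,\sigma)\times\N(m_T,\sigma)$. As $(m_T,\sigma,D_T)$ is good, this probability is at least $\frac12e^{-2D_T}$. Therefore
\[
\Pr_{\mu_\eta}[f=1]=\Psi_0(0)\ge4^{-T}\cdot\tfrac12e^{-2D_T}=\exp\big(-O_\eta(c^{3/2})\big).\qedhere
\]
\end{proof}

\subsection{Proving the Stage Lemma}

Replacing $f(x,y)$ by $f(m+\sqrt s\,x,\,m+\sqrt s\,y)$ preserves Assumption~\ref{ass}, so we may take $m=0$ and $s=1$. Let $P,Q$ witness that $(0,1,D)$ is good. We use two published results.

\begin{lemma}[Talagrand \cite{Tal96}]\label{lem:talagrand}
For every distribution $P$ on $\R^n$ there is a coupling of $\bm g\sim\gamma$ and $\bm x\sim P$ with $\E\|\bm g-\bm x\|_2^2\le2\,\KL(P\,\|\,\gamma)$.
\end{lemma}

\begin{lemma}[Hadar, Liu, Polyanskiy, and Shayevitz \cite{HLPS19}]\label{lem:hlps}
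Consider an interactive protocol of cost $c$ on $\R^n\times\R^n$, with private coins allowed. Let $\pi_\rho$ be the distribution of its transcript when the $n$ pairs of input coordinates are independent pairs of standard Gaussians with correlation $\rho$. Then $\KL(\pi_\rho\,\|\,\pi_0)\le\rho^2c\ln2$.
\end{lemma}

Their main inequality bounds this divergence by $\rho^2$ times the mutual information between the transcript and the inputs. That information is at most $c\ln2$.

Since $\KL(P\,\|\,\gamma)\le D$, Lemma~\ref{lem:talagrand} provides a randomized map $K_P$ such that, for $\bm g\sim\gamma$,
\begin{equation}\label{eq:transport}
K_P(\bm g)\sim P\qquad\text{and}\qquad\E\|\bm g-K_P(\bm g)\|_2^2\le2D.
\end{equation}
Define $K_Q$ in the same way.

\begin{definition}[Perturbed distribution]
Draw independent $\bm w,\bm z,\bm z'\sim\gamma$ and set
\[
\bm g:=\sqrt\delta\,\bm w+\sqrt{1-\delta}\,\bm z,\qquad
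\bm g':=\sqrt\delta\,\bm w+\sqrt{1-\delta}\,\bm z',\qquad
\bm x:=K_P(\bm g),\qquad\bm y:=K_Q(\bm g'),
\]
using fresh coins for each map. Let $\nu$ be the distribution of $(\bm x,\bm y)$.
\end{definition}

Given $\bm w=w$, the variables $\bm x$ and $\bm y$ are independent. Call their conditional distributions $P_w$ and $Q_w$, and put $\gamma_w:=\N(\sqrt\delta\,w,1-\delta)$. The next two lemmas are proved in Section~\ref{sec:completing-stage}.

\begin{lemma}[Closeness Lemma]\label{lem:closeness}
Every deterministic protocol $\Pi$ of cost $c$ satisfies
\[
\Pr_\nu[\Pi=1]\ge\Pr_{P\times Q}[\Pi=1]-0.1.
\]
\end{lemma}

\begin{lemma}[Deficit Lemma]\label{lem:deficit}
Let $\lambda:=200\delta D+100$. There are sets $A_w\subseteq\R^n$ such that $\Pr[\bm x\notin A_{\bm w}]\le0.01$ and
\[
P_w(E)\le e^{D+\lambda}\gamma_w(E)\qquad\text{for all $w$ and all }E\subseteq A_w.
\]
The same holds for $\bm y$ and $Q_w$, with sets $B_w$.
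\end{lemma}

\begin{proof}[Proof of the Stage Lemma]
Fix the coins of the protocol in Assumption~\ref{ass} to obtain a deterministic protocol $\Pi$ with error at most $0.01$ on $\frac12(P\times Q+\nu)$. This is the step that needs $f$ to be total. The error of $\Pi$ is at most $0.02$ on each of the two components. Thus $\Pr_{P\times Q}[\Pi=1]\ge0.48$, and the Closeness Lemma gives $\Pr_\nu[\Pi=1]\ge0.38$.

For each $w$ and each $1$-leaf $A\times B$ of $\Pi$, call $(A\cap A_w)\times(B\cap B_w)$ a \emph{$w$-cell}. By the Deficit Lemma, $(\bm x,\bm y)$ lies in a $\bm w$-cell with probability at least $0.36$. We discard two kinds of $w$-cells, measuring both with $P_w\times Q_w$.
\begin{itemize}
\item Cells of measure less than $2^{-c}/100$. There are at most $2^c$ cells for each $w$, so these account for probability at most $0.01$.
\item Cells in which $f=0$ on more than half of the measure. These account for probability at most $2\Pr_\nu[\Pi=1\wedge f=0]\le0.04$.
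\end{itemize}
So, with probability at least $0.31$ over $\bm w$, some $\bm w$-cell survives.

Let $A'\times B'$ be a surviving $w$-cell, and let $P':=P_w(\cdot\mid A')$ and $Q':=Q_w(\cdot\mid B')$. Then $\Pr_{P'\times Q'}[f=1]\ge1/2$. Both $P_w(A')$ and $Q_w(B')$ are at least $2^{-c}/100$. Hence $P'$ and $Q'$ have deficit in $\gamma_w$ at most
\[
D+\lambda+c\ln2+\ln100\le(1+200\delta)D+c+105.\qedhere
\]
\end{proof}

\section{Completing the Stage Lemma}\label{sec:completing-stage}

\subsection{Closeness Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:closeness}]
Consider the private-coin protocol in which Alice applies $K_P$ to her input, Bob applies $K_Q$ to his, and they run $\Pi$ on the results. Its cost is $c$. On independent Gaussian inputs it runs $\Pi$ on $P\times Q$. The pair $(\bm g,\bm g')$ has correlation $\delta$ in each coordinate, so on $\delta$-correlated inputs it runs $\Pi$ on $\nu$. By Lemma~\ref{lem:hlps} and Pinsker's inequality, the two transcript distributions are within total variation distance $\sqrt{\delta^2c\ln2/2}\le0.1$.
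\end{proof}

\subsection{Deficit Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:deficit}]
Let $\phi$ be the density of $\gamma$, and let $\kappa(\cdot\mid g)$ be the density of $\N(\sqrt\delta\,g,1-\delta)$. This is the conditional density of $\bm w$ given $\bm g=g$. Since $\bm w$ and $\bm x$ are independent given $\bm g$, the conditional density of $\bm w$ given $\bm x=x$ is
\[
\bar\kappa(w\mid x):=\E[\kappa(w\mid\bm g)\mid\bm x=x]>0.
\]
Bayes' rule gives
\[
\frac{d\gamma_w}{d\gamma}(x)=\frac{\kappa(w\mid x)}{\phi(w)}
\qquad\text{and}\qquad
\frac{dP_w}{dP}(x)=\frac{\bar\kappa(w\mid x)}{\phi(w)}.
\]
Writing $\Lambda(w,x):=\ln\big(\bar\kappa(w\mid x)/\kappa(w\mid x)\big)$, we obtain
\[
\frac{dP_w}{d\gamma_w}(x)=\frac{dP}{d\gamma}(x)\cdot e^{\Lambda(w,x)}\le e^{D+\Lambda(w,x)}.
\]
So the sets $A_w:=\{x:\Lambda(w,x)\le\lambda\}$ satisfy the required density bound.

It remains to bound the upper tail of $\bm\Lambda:=\Lambda(\bm w,\bm x)$. By convexity of $\KL$ in its first argument, and then by \eqref{eq:transport},
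\begin{align*}
\E[\bm\Lambda]
&=\E\big[\KL\big(\bar\kappa(\cdot\mid\bm x)\,\|\,\kappa(\cdot\mid\bm x)\big)\big]
\le\E\big[\KL\big(\kappa(\cdot\mid\bm g)\,\|\,\kappa(\cdot\mid\bm x)\big)\big]\\
&=\frac{\delta}{2(1-\delta)}\,\E\|\bm g-\bm x\|_2^2\le2\delta D.
\end{align*}
Moreover, $\E[e^{-\bm\Lambda}]=\E\int\kappa(w\mid\bm x)\,dw=1$. Since $\max(t,0)\le t+e^{-t}$ for all real $t$, we get $\E[\max(\bm\Lambda,0)]\le2\delta D+1=\lambda/100$. Markov's inequality now gives $\Pr[\bm\Lambda>\lambda]\le0.01$. The argument for $\bm y$ is identical.
\end{proof}

\section{Proof of the Upper Bound}

We now prove Theorem~\ref{thm:upper}; notation from the lower bound is no longer in force. Let $k:=\RCC(F)$, assume that $n$ is sufficiently large, and set
\[
T:=\lceil n^{1/4}\rceil,\qquad g:=\lceil160n/T\rceil,\qquad N:=gT,\qquad v:=\frac1{20T}.
\]

As in Newman's theorem \cite{New91}, sample $N$ deterministic protocols from a cost-$k$ protocol for $F$. On a fixed input in the promise, fewer than $0.6N$ of them are correct with probability at most $e^{-2N/225}<4^{-n}$. Fix a sample for which this happens on no input. Arrange the outputs as a matrix $z=z(x,y)\in\zo^{g\times T}$, and let $\mu$ be its average entry. Then
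\begin{equation}\label{eq:gap}
F(x,y)=1\ \Longrightarrow\ \mu\ge0.6,\qquad\qquad F(x,y)=0\ \Longrightarrow\ \mu\le0.4.
\end{equation}
The players can learn any entry $z_{i,j}$ with $k$ bits. By summing over $1$-leaves, $z_{i,j}$ is also the inner product of two vectors in $\zo^{2^k}$, one known to each player.

A \emph{test} is a map $\Gamma\colon[g]\to[T]$, which picks one entry in each row. Its \emph{estimate} is $e(\Gamma):=\frac1g\sum_iz_{i,\Gamma(i)}$. Fix a prime $p$ with $(g+1)^2<p\le2(g+1)^2$, and set
\[
d:=\lceil\sqrt{\log T}\,\rceil,\qquad r:=2^d,\qquad\Sigma:=\F_p^{\,r},\qquad q:=\lceil512v^{-2}\ln|\Sigma|\rceil.
\]
For large $n$ we have $r^d\ge T$, $r=2^{O(\sqrt{\log n})}$, $p\ge2rdn$, and $q\le g$. We call the elements of $\Sigma$ \emph{records}, and write $\Sigma^{<T}$ for the set of strings of fewer than $T$ records.

\subsection{The Two Ingredients}

The first lemma records an adaptive sequence of inner products in a form that can be checked at any point in time.

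\begin{lemma}[Trace Lemma]\label{lem:trace}
Suppose that for each $u\in\Sigma^{<T}$, Alice knows a vector $a_u(x)\in\F_p^\ell$ and Bob knows a vector $b_u(y)\in\F_p^\ell$. Then each input $(x,y)$ can be assigned a \emph{trace} $h=(h_1,\dots,h_T)\in\Sigma^T$ with the following properties.
\begin{enumerate}
\item The first entry of $h_t$ is $\langle a_u(x),b_u(y)\rangle$, where $u=h_{<t}$.
\item Given $h_{<t}$, the players can compute $h_t$ deterministically with $O(r\ell\log p)$ bits.
\item Given any string $u$ of at most $T$ records, they can check whether $u$ is a prefix of $h$ with $O(r^2d\,\ell\log p)$ bits and error at most $1/n$.
\end{enumerate}
\end{lemma}

The second lemma assigns a test $\Gamma_u$ to each $u\in\Sigma^{<T}$ so that few strings look misleading on a sample of rows. Let $\bar z_i$ be the average of row $i$. For a nonempty set $S\subseteq[g]$, put
\[
\Delta_S(u):=\frac1{|S|}\sum_{i\in S}\big(z_{i,\Gamma_u(i)}-\bar z_i\big),
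\qquad\text{so that}\qquad\Delta_{[g]}(u)=e(\Gamma_u)-\mu.
\]

\begin{definition}[The list]\label{def:list}
Define $\cL(S,z)\subseteq\Sigma^{<T}$ by induction on length. A string $u$ belongs to $\cL(S,z)$ if there is a $j\in\{1,\dots,|u|+1\}$ such that
\begin{itemize}
\item $|\Delta_S(u)|\ge jv/8$, and
\item either $j=|u|+1$, or the prefix of $u$ of length $|u|-j$ belongs to $\cL(S,z)$.
\end{itemize}
\end{definition}

Note that $\cL(S,z)$ depends on $z$ only through the rows in $S$.

\begin{lemma}[List Lemma]\label{lem:list}
The tests $\Gamma_u$ can be chosen so that $|\cL(S,z)|<2N$ for every $z\in\zo^{g\times T}$ and every $S\subseteq[g]$ of size $q$.
\end{lemma}

Both lemmas are proved in Section~\ref{sec:completing-upper}.

\subsection{The Completion}

Fix the tests from the List Lemma. For $u\in\Sigma^{t-1}$, the integer
\[
\sum_{i=1}^gz_{i,\Gamma_u(i)}+(g+1)\sum_{i=1}^gz_{i,t}
\]
is less than $p$, and it determines both sums. It can be written as $\langle a_u(x),b_u(y)\rangle$ with vectors of dimension $\ell:=2^{k+1}g$. Apply the Trace Lemma to these vectors, and let $h$ be the trace of $(x,y)$. The record $h_t$ reveals the weight of column $t$ and the estimate $e_t:=e(\Gamma_{h_{<t}})$.

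Define thresholds by $\theta_1:=1/2$ and
\[
\theta_{t+1}:=
\begin{cases}
\theta_t+v&\text{if }e_t\le\theta_t,\\
\theta_t-v&\text{if }e_t>\theta_t,
\end{cases}
\]
and let
\[
f(x,y)=1\quad\Longleftrightarrow\quad\mu>\theta_{T+1}.
\]
This is a total function of $(x,y)$. Since $\theta_{T+1}\in[0.45,0.55]$, it is a completion of $F$ by \eqref{eq:gap}. The prefix $h_{\le t}$ determines $\theta_{t+1}$. The whole trace determines $\mu$, and hence $f(x,y)$.

Call step $t$ \emph{surprising} if $|\theta_t-\mu|\ge v/2$ and the threshold moves in the direction of $\mu$. Let $t_1<\dots<t_J$ be the surprising steps, and put $t_0:=0$.

\begin{claim}\label{claim:walk}
\begin{enumerate}
\item For every $i\in[J]$, we have $|e_{t_i}-\mu|\ge(t_i-t_{i-1})v/4$.
\item If $t_J+2\le t\le T+1$, then $|\theta_t-\mu|\ge v/2$, and $f(x,y)=1$ if and only if $\mu>\theta_t$.
\end{enumerate}
\end{claim}
\begin{proof}
Consider a step that is not surprising. If it starts at distance less than $v/2$ from $\mu$, then it ends at distance more than $v/2$. Otherwise the threshold stays on the same side of $\mu$, and its distance grows by $v$. This proves the second item.

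In a surprising step, $\theta_t$ lies between $\mu$ and $e_t$, so $|e_t-\mu|\ge|\theta_t-\mu|$. Let $j:=t_i-t_{i-1}$. If $j=1$, then $|\theta_{t_i}-\mu|\ge v/2$ by definition. If $j\ge2$, the preceding $j-1$ steps are not surprising, and so $|\theta_{t_i}-\mu|\ge v/2+(j-2)v\ge jv/4$.
\end{proof}

\subsection{The Protocol}

The players compute $f$ as follows. The loop in Step~2 is the halving algorithm from online learning \cite{Lit88}.

\begin{enumerate}
\item \emph{Sample.} Publicly choose a uniform $q$-element set $S\subseteq[g]$, and learn all entries of $z$ in these rows. Compute $\cL:=\cL(S,z)$ and $\hat\mu:=\frac1q\sum_{i\in S}\bar z_i$.
\item \emph{Search.} Let $u^*$ be the empty string. While $\cL$ is nonempty, let $u$ be the longest string that is a prefix of more than half of the members of $\cL$. Check whether $u$ is a prefix of $h$.
\begin{itemize}
\item If not, delete from $\cL$ every string that has $u$ as a prefix.
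\item If so, replace $u^*$ by $u$ if $u$ is longer. Compute the record $\beta$ that follows $u$, and keep in $\cL$ only the strings that have $u\beta$ as a prefix.
\end{itemize}
\item \emph{Finish.} Extend $u^*$ by two more records, stopping if the length reaches $T$. Let $t$ be the resulting length. If $t=T$, read off $f(x,y)$. Otherwise, output $1$ if and only if $\hat\mu>\theta_{t+1}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:upper} given Lemmas~\ref{lem:trace} and~\ref{lem:list}]
\emph{Cost.} Step~1 costs $kqT=O(kT^3r\log n)$ bits. Each iteration of Step~2 at least halves $\cL$; in the second case this follows from the maximality of $u$. By the List Lemma there are $O(\log n)$ iterations, whatever the outcomes of the checks. Steps~2 and~3 therefore cost $O(r^2d\,2^kg\log^2n)$ bits. Both $T^3$ and $g$ are $O(n^{3/4})$, so the total is $2^kn^{3/4}2^{O(\sqrt{\log n})}$.

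\emph{Correctness.} Fix $(x,y)$. This fixes $z$ and $h$, neither of which depends on $S$. Hoeffding's inequality also holds for sampling without replacement \cite{Hoe63}. For terms in $[-1,1]$, it bounds the probability that a mean of $q$ samples is off by more than $v/8$ by $2e^{-qv^2/128}\le2|\Sigma|^{-4}$. So, with probability $1-o(1)$,
\begin{equation}\label{eq:accurate}
|\hat\mu-\mu|\le v/8\qquad\text{and}\qquad\big|\Delta_S(h_{<t})-(e_t-\mu)\big|\le v/8\quad\text{for all }t\in[T].
\end{equation}
With probability $1-o(1)$, all checks in Step~2 are also correct. Assume that both events occur.

By Claim~\ref{claim:walk} and \eqref{eq:accurate}, we have $|\Delta_S(h_{<t_i})|\ge(t_i-t_{i-1})v/8$ for every $i\in[J]$. Taking $j=t_i-t_{i-1}$ in Definition~\ref{def:list} shows, by induction on $i$, that $h_{<t_i}\in\cL(S,z)$.

Throughout Step~2, the string $u^*$ is a prefix of $h$. A prefix of $h$ can be deleted from $\cL$ only in the second case, and only if it is a prefix of the current $u$. Since every string is eventually deleted, the search ends with $|u^*|\ge t_J-1$. (This is trivial if $J=0$.)

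In Step~3, either $t=T$ and the output is correct, or $t\ge t_J+1$. In the latter case, Claim~\ref{claim:walk} applies to $\theta_{t+1}$. By \eqref{eq:accurate}, $\hat\mu$ and $\mu$ lie on the same side of $\theta_{t+1}$, so the output is again $f(x,y)$.
\end{proof}

\section{Completing the Upper Bound}\label{sec:completing-upper}

\subsection{Trace Lemma}

Following \cite{AW09}, we view the inner products as values of a low-degree polynomial. The extra work is to release the redundant values of this polynomial a few at a time, while keeping every prefix checkable.

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
\emph{The schedule.} Let $G:=\{0,\dots,2r-1\}^d\subseteq\F_p^d$. Give each $\xi\in G$ the integer \emph{release time}
\[
\tau(\xi):=1+\sum_{i=1}^d\xi_ir^{d-i}.
\]
At most $2^d=r$ points share a release time. Indeed, the time determines $\xi_d$ modulo $r$, which leaves two choices; these then determine $\xi_{d-1}$ modulo $r$, and so on. For each $t\in[r^d]$, exactly one point $\xi^t$ of the subgrid $\{0,\dots,r-1\}^d$ has release time $t$.

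Let $L_t$ be the polynomial of individual degree less than $r$ that is $1$ at $\xi^t$ and $0$ on the rest of the subgrid. For vectors $a_1,b_1,\dots,a_T,b_T\in\F_p^\ell$, define
\[
A(\xi):=\sum_{t=1}^TL_t(\xi)a_t,\qquad B(\xi):=\sum_{t=1}^TL_t(\xi)b_t,\qquad H(\xi):=\langle A(\xi),B(\xi)\rangle.
\]
Then $H$ has individual degree less than $2r$, and $H(\xi^t)=\langle a_t,b_t\rangle$.

Each $L_t$ is a product of univariate Lagrange polynomials. So if $\xi\in G$ and $L_t(\xi)\ne0$, then in each coordinate either $\xi_i=\xi^t_i$ or $\xi_i\ge r>\xi^t_i$. This forces $t\le\tau(\xi)$. Consequently,
\begin{equation}\label{eq:causal}
\text{for $\xi\in G$, the vectors $A(\xi)$ and $B(\xi)$ depend only on those $a_t,b_t$ with $t\le\tau(\xi)$.}
\end{equation}

\emph{The trace.} For $t=1,\dots,T$ in turn, put $a_t:=a_{h_{<t}}(x)$ and $b_t:=b_{h_{<t}}(y)$. Let $h_t$ list the values $H(\xi)$ with $\tau(\xi)=t$, in a fixed order starting with $\xi^t$, and padded with zeros to length $r$. This is well defined by \eqref{eq:causal}, and property~1 holds. For property~2, Alice sends $A(\xi)$ for each of these points, and Bob announces the inner products.

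\emph{Checking a prefix.} Let $u$ have length $t\ge1$. The players reject if its padding is wrong. Otherwise, they form polynomials $A^u,B^u,H^u$ from the vectors $a_{u_{<s}}(x),b_{u_{<s}}(y)$ for $s\le t$, using zero vectors for $s>t$. The string $u$ claims a value for each point of $G_t:=\{\xi\in G:\tau(\xi)\le t\}$.

If $u_{<s}=h_{<s}$ and $s\le t$, then \eqref{eq:causal} shows that $H^u$ and $H$ agree on the points released at time $s$. By induction on $s$, the string $u$ is a prefix of $h$ if and only if all its claims agree with $H^u$.

A \emph{box} of level $i$ is the set of points of $G$ whose first $i$ coordinates equal a given $\pi=(\pi_1,\dots,\pi_i)$. Call a box \emph{full} if it lies inside $G_t$, and \emph{partial} if it meets $G_t$ but is not full. The maximal full boxes partition $G_t$. We claim that there are at most $6r^2d$ of them.

To see this, put $\omega:=\sum_{j\le i}\pi_jr^{i-j}$. Since $(2r-1)/(r-1)\le3$, all release times in the box lie in the interval
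\[
\big[\,1+\omega r^{d-i},\ \ 1+(\omega+3)r^{d-i}\,\big).
\]
For a partial box this interval contains $t$, which leaves at most three values of $\omega$ at each level. Each value comes from at most $2^i\le r$ choices of $\pi$. Boxes of level $d$ are single points and are never partial, so there are at most $3rd$ partial boxes. The box $G$ is not full, because its last release time exceeds $r^d\ge T$. Hence every maximal full box is one of the $2r$ children of a partial box, which proves the claim.

On each maximal full box $\pi$, the players interpolate the claimed values by the unique polynomial of individual degree less than $2r$ in the remaining $d-i$ variables. This polynomial equals $H^u(\pi,\cdot)$ exactly when all claims on the box agree with $H^u$. They compare the two at a public random point $\zeta\in\F_p^{d-i}$, for which Alice only needs to send $A^u(\pi,\zeta)$. They accept if every comparison succeeds.

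The cost is $O(r^2d\,\ell\log p)$. A prefix of $h$ is always accepted. By the Schwartz--Zippel lemma, any other string is accepted with probability at most $2rd/p\le1/n$.
\end{proof}

\subsection{List Lemma}

We label the tree of histories at random, much as in the existence proof for tree codes \cite{Sch96}.

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Choose the tests $\Gamma_u$ independently and uniformly, and fix $S$ and $z$. The variables $\Delta_S(u)$ are then independent. Each is an average of $q$ independent terms of mean zero, and each term ranges over an interval of length $1$. Hoeffding's inequality gives, for every $j\ge1$,
\begin{equation}\label{eq:tail}
\Pr\big[|\Delta_S(u)|\ge jv/8\big]\le2e^{-qv^2j^2/32}\le2|\Sigma|^{-16j}.
\end{equation}

Suppose that $|\cL(S,z)|\ge M:=2N$, and take $M$ shortest members of the list. For each such $u$, choose a value $j_u$ as in Definition~\ref{def:list}. Make $u$ a child of its prefix of length $|u|-j_u$, or of an artificial root if $j_u=|u|+1$. This produces a rooted tree on the artificial root and $M$ distinct strings, each of which satisfies $|\Delta_S(u)|\ge j_uv/8$.

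We take a union bound over all such trees. There are at most $4^M$ ordered rooted trees with $M$ edges. Given a parent and a value $j$, there are at most $|\Sigma|^j$ choices for the child. Since the $M$ strings are distinct, the probabilities in \eqref{eq:tail} multiply, and
\[
\Pr\big[|\cL(S,z)|\ge M\big]
\le4^M\Big(\sum_{j\ge1}|\Sigma|^j\cdot2|\Sigma|^{-16j}\Big)^M
\le\big(16\,|\Sigma|^{-15}\big)^M\le2^{-M}.
\]
There are at most $2^{g+N}<2^M$ pairs $(S,z)$, so some choice of tests works for all of them.
\end{proof}

\end{document}
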